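# Noncommutative deformations of double EPW-sextics

Claude

*Autonomous unpublished manuscript*

**Contents.** 0. Introduction. 1. Tautological functors. 2. Simultaneous deformation. 3. Tenfolds attached to double EPW-sextics. 4. Appendix: Change of polarization.

## 0. Introduction

Let $V$ be a complex vector space of dimension $6$ and let $A\subset\bigwedge^3V$ be a general Lagrangian subspace. The points $[v]\in\mathbb P(V)$ such that $A$ meets $v\wedge\bigwedge^2V$ form a sextic hypersurface, which has a natural double cover $X_A$. O'Grady [OG2, OG3] proved that $X_A$ is a hyperkähler (HK) fourfold of type $K3^{[2]}$, and that these *double EPW-sextics* form a locally complete family of polarized varieties. The proof in [OG3] passes through a divisor $\Delta$, at whose general point a small resolution of $X_A$ is the Hilbert square of a $K3$ surface. Thus $K3$ surfaces account for $19$ of the $20$ moduli. The last modulus was explained later: the general $X_A$ is a moduli space of objects on a *noncommutative* $K3$ surface [PPZ].

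The same problem arises for O'Grady's ten-dimensional deformation type $OG10$, whose polarized members have $21$ moduli. The modular constructions of [OG1], [LPZ] and [Bo2] give $19$, $20$ and $20$ moduli, and they always produce Picard number at least $2$. As far as we know, no modular description of a locally complete family has been given. We will show that the last modulus comes from noncommutative deformations of fourfolds such as $X_A$.

By a *noncommutative HK fourfold* we mean a smooth proper category $\mathcal C$ such that:

- the Serre functor is isomorphic to $[4]$;
- $HH^i(\mathcal C)$ has dimension $1,23,276,23,1$ for $i=0,2,4,6,8$, and vanishes for all other $i$;
- the product $\operatorname{Sym}^2HH^2(\mathcal C)\to HH^4(\mathcal C)$ is bijective.

The derived category $D(X)$ of a projective fourfold of type $K3^{[2]}$ is an example, because $HH^*(X)\cong H^*(X,\bigwedge^*T_X)\cong H^*(X,\mathbb C)$ as rings [CV]. We say that $\mathcal C$ is *of type* $K3^{[2]}$ if it is joined to such a $D(X)$ by a chain of families of noncommutative HK fourfolds over connected varieties.

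**Main Theorem.** *Let $\mathcal P$ be any component of the moduli space of polarized HK manifolds of type $OG10$. There exist a smooth connected affine variety $S$ of dimension $21$, a locally complete family $\{M_s\}_{s\in S}$ of members of $\mathcal P$, and a smooth proper family of categories $\{\mathcal C_s\}_{s\in S}$ such that the following hold.*

1. *Every $\mathcal C_s$ is a noncommutative HK fourfold of type $K3^{[2]}$.*
2. *Every $M_s$ is a moduli space of objects of $\mathcal C_s$. More precisely, it is an open subspace of the moduli space of simple objects of $\mathcal C_s$.*
3. *The Kodaira–Spencer map $T_sS\to HH^2(\mathcal C_s)$ is injective for all $s$. For very general $s$, the category $\mathcal C_s$ is not the derived category of a smooth projective variety, twisted or not.*

*Moreover:*

4. *Let $X$ be a general double EPW-sextic, or a general member of any other component of the moduli space of polarized fourfolds of type $K3^{[2]}$. Then $D(X)$ is a fiber of a family as above, for a suitable $\mathcal P$.*

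It is instructive to put these statements next to the known ones in the theory of $K3$ categories, see [KP, BLMNPS, PPZ].

- (1′) The Kuznetsov components of Gushel–Mukai fourfolds are deformations of derived categories of $K3$ surfaces.
- (2′) The general $X_A$ is a moduli space of objects in one of them.
- (3′) They have $20$ moduli, and the very general one does not come from a twisted $K3$ surface.

So $X_A$ is the moduli space in Item (2′), while in Item (4) it takes the place of the $K3$ surface. There is one important difference. Items (1′)–(3′) start from a Fano variety, and here we know of none. We construct the categories directly from the tenfolds.

The starting point is a theorem of Bottini [Bo2], recalled as Theorem 1.6. It realizes the tenfolds of Laza, Saccà and Voisin [LSV] as moduli spaces of sheaves on varieties of lines of cubic fourfolds. We encode the derived category of the fourfold as an algebra in the category of kernels on $M\times M$, where $M$ is the tenfold. The obstruction to deforming this algebra together with $M$ lies in a one-dimensional space. It is detected by the determinant of the kernel, and therefore it vanishes.

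The idea of deforming a category through a (co)monad on a moduli space is due to Markman and Mehrotra [MM]. They applied it to $K3$ surfaces by means of hyperholomorphic sheaves; see also [Ad]. The use of determinants to kill obstructions goes back to Mukai and Artamkin. Infinitesimal noncommutative deformations of sheaves on HK manifolds were studied by Markman [Ma2] and Beckmann [Be], following Toda [Tod]; see the survey [BMS]. Bottini [Bo1, Bo2] also moved his sheaves to other commutative fourfolds, using derived equivalences and twistor lines. Subsections 3.1 and 3.2 are a variant of that idea which does not need stability.

The theorem concerns general members of each moduli space, and we do not prove it for every member. We do not construct a stability condition on $\mathcal C_s$, nor an embedding of $\mathcal C_s$ in the derived category of a variety.

Section 1 isolates the properties of a universal family that we need, and verifies them in Bottini's example. Section 2 contains the deformation argument. Section 3 treats double EPW-sextics and completes the proof. The Appendix explains how to pass from one polarization to all others.

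**Notation and conventions.** We work over $\mathbb C$. *General* means belonging to a dense Zariski open subset. A manifold of type $OG10$ has $b_2=24$ and no odd rational cohomology [dCRS].

*Algebra* means unital dg algebra. Tensor products and Hom's are derived unless a model has been chosen. An $R$-algebra $C$ is *proper* if it is perfect over $R$, and *smooth* if it is perfect over $C^e=C^{\rm op}\otimes_RC$. A *family of categories* over $\operatorname{Spec}R$ is the category of perfect modules over a smooth proper $R$-algebra. Functors are given by bimodules. They have right adjoints $\Phi^R$, and $\operatorname{Ext}^*(\Phi,\Phi)$ is computed among bimodules. An object $E$ is *simple* if $\operatorname{Ext}^{<0}(E,E)=0$ and $\operatorname{Hom}(E,E)=\mathbb C$. Simple objects are parametrized by an algebraic space [Li, TV].

Let $M$ be smooth and projective over an affine base, and let $\theta\in H^2(M,\mu_n)$. We write $D(M,\theta)$ for the category of $\theta$-twisted perfect complexes. It has a generator $G$ [To2]. The algebra $B=\operatorname{REnd}(G)$ is smooth and proper, and perfect $B$-bimodules are the same as twisted perfect complexes on the fiber square of $M$.

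A *small extension* $R'\to R$ is a surjection of local Artin $\mathbb C$-algebras with one-dimensional kernel $\mathbb C\epsilon$. We use two standard facts about the obstruction in $\operatorname{Ext}^2$ to lifting a perfect complex or module from $R$ to $R'$, see [Li, Lo, STV].

- (O1) It is compatible with pull-backs and with $R'$-linear equivalences. For a semi-free module it is represented by the square of a lifted differential.
- (O2) For a perfect complex, its trace is the obstruction to lifting the determinant.

## 1. Tautological functors

We introduce tautological functors in Subsection 1.1, and show in Subsection 1.2 that the notion is open in families. Subsection 1.3 provides the first examples.

### 1.1. Definition and first order computations

Let $M$ be projective of type $OG10$, let $\theta\in H^2(M,\mu_{27})$, and let $\mathcal C$ be a noncommutative HK fourfold. Consider a functor
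$$\Phi\colon D(M,\theta)\longrightarrow\mathcal C,\qquad E_m:=\Phi(\mathcal O_m).$$
Let $\mathcal K$ be the kernel of $\Phi^R\Phi$, a twisted complex on $M\times M$. Let $\delta\colon M\to M\times M$ be the diagonal, and let $\mathcal Q$ be the cone of the unit $\delta_*\mathcal O_M\to\mathcal K$. The derived fiber of the unit at $(m,m')$, shifted by $[-10]$, is the map
$$\operatorname{RHom}(\mathcal O_{m'},\mathcal O_m)\longrightarrow\operatorname{RHom}(E_{m'},E_m).\tag{1.1}$$

**Definition 1.1.** The functor $\Phi$ is *tautological* if the following hold.

- (a) $\operatorname{Ext}^{\le0}(E_{m'},E_m)=0$ for $m\ne m'$. Moreover the map $\bigwedge^iT_mM=\operatorname{Ext}^i(\mathcal O_m,\mathcal O_m)\to\operatorname{Ext}^i(E_m,E_m)$ is bijective for all $m$ and all $i\le2$.
- (b) The counit $\Phi\Phi^R\to\operatorname{Id}_{\mathcal C}$ has a section.
- (c) The line bundle $\det\mathcal K$ is trivial.

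By (a) and Serre duality, the non-zero groups $\operatorname{Ext}^i(E_m,E_m)$ have dimensions $1,10,45,10,1$. Hence
$$\operatorname{rk}\mathcal K=\chi(E_m,E_m)=27.\tag{1.2}$$
In particular $\det\mathcal K$ is an untwisted line bundle, so that (c) makes sense.

**Claim 1.2.** *If $\Phi$ is tautological, then $m\mapsto E_m$ is an open immersion of $M$ in the moduli space of simple objects of $\mathcal C$.*

*Proof.* By (a) this morphism is injective, and bijective on tangent spaces. A morphism from a smooth variety which is bijective on tangent spaces is étale. ∎

**Proposition 1.3.** *Let $\Phi$ be tautological. Then:*

1. *$\operatorname{Ext}^i(\Phi,\Phi)=0$ for odd $i$.*
2. *The map $HH^2(D(M,\theta))\to\operatorname{Ext}^2(\Phi,\Phi)$ is an isomorphism of $24$-dimensional spaces.*
3. *The map $HH^*(\mathcal C)\to\operatorname{Ext}^*(\Phi,\Phi)$ is injective.*

*Proof.* By adjunction,
$$\operatorname{Ext}^*(\Phi,\Phi)=\operatorname{Ext}^*(\delta_*\mathcal O_M,\mathcal K)=H^*(M,\delta^!\mathcal K).$$
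The complex $\delta^!\mathcal K$ is the relative endomorphism complex of the family $\{E_m\}$. The cohomology groups of its fibers have constant dimension, so its cohomology sheaves $\mathcal H^q$ are locally free. Condition (a), relative Serre duality and the symplectic form of $M$ give
$$(\mathcal H^0,\dots,\mathcal H^4)\cong(\mathcal O_M,\ \Omega^1_M,\ \Omega^2_M,\ \Omega^1_M,\ \mathcal O_M).\tag{1.3}$$
Thus $H^p(M,\mathcal H^q)=0$ when $p+q$ is odd. This proves (1), and it shows that the hypercohomology spectral sequence degenerates.

The spectral sequence $H^p(M,\bigwedge^qT_M)\Rightarrow HH^{p+q}(D(M,\theta))$ degenerates for the same reason. The unit maps it to the previous one, bijectively on the terms with $q\le2$. In total degree $2$ the dimension is $1+22+1$. This proves (2).

Lastly, $\operatorname{Ext}^*(\Phi,\Phi)=\operatorname{Ext}^*(\Phi\Phi^R,\operatorname{Id})$, and the map in (3) is composition with the counit. It is injective by (b). ∎

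The category of perfect bimodules over $\mathcal C$ has Serre functor $[8]$. Hence, for any $\Phi$,
$$\operatorname{Ext}^i(\operatorname{Id},\Phi\Phi^R)\cong\operatorname{Ext}^{8-i}(\Phi,\Phi)^\vee.\tag{1.4}$$

### 1.2. Families

**Lemma 1.4.** *Let $S$ be an affine variety and $\mathcal M\to S$ a smooth projective family of manifolds of type $OG10$. Let $\theta\in H^2(\mathcal M,\mu_{27})$, and let $\Phi\colon D(\mathcal M,\theta)\to\mathcal C$ be an $S$-linear functor to a family of categories. Suppose that, for some point $0\in S$, the category $\mathcal C_0$ is a noncommutative HK fourfold and $\Phi_0$ is tautological. Then the same holds in a Zariski neighborhood of $0$.*

*Proof.* Let $\mathsf S$ be the relative Serre functor. The complexes
$$\operatorname{RHom}(\operatorname{Id},\operatorname{Id}),\qquad\operatorname{RHom}(\operatorname{Id},\mathsf S[-4]),\qquad\operatorname{RHom}(\operatorname{Id},\Phi\Phi^R)$$
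are perfect on $S$ and commute with base change. Their fibers at $0$ have only even cohomology; for the third one, use (1.4) and Proposition 1.3. So near $0$ each of them is a direct sum of shifted vector bundles.

It follows that the dimensions of $HH^i(\mathcal C_s)$ are constant near $0$. It also follows that the isomorphism $\operatorname{Id}\to\mathsf S_0[-4]$ and the section of the counit extend to morphisms near $0$. Being an isomorphism is an open condition. Therefore the nearby $\mathcal C_s$ are noncommutative HK fourfolds, and (b) holds for them.

Given Serre duality and (1.2), condition (a) is equivalent to the following statement: the fibers of $\mathcal Q[-10]$ have no cohomology in degrees $\le0$, and along the diagonal they have none in degrees $\le1$. This is open on $S$, by semicontinuity and properness. Condition (c) is equivalent to $c_1(\det\mathcal K)=0$, so it is open too. ∎

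### 1.3. Moduli of complexes on a fourfold

Let $X$ be projective of type $K3^{[2]}$, and let $\mathcal N_X$ be the moduli space of simple objects of $D(X)$.

**Proposition 1.5.** *Let $M$ be projective of type $OG10$, and let $M\to\mathcal N_X$, $m\mapsto E_m$, be an étale holomorphic map. Suppose that:*

1. *$\chi(E_m,E_m)=27$;*
2. *$\operatorname{Ext}^{\le0}(E_{m'},E_m)=0$ for $m\ne m'$;*
3. *the map $\bigwedge^2T_mM\to\operatorname{Ext}^2(E_m,E_m)$ is injective for one point $m=m_0$.*

*Then there exist $\theta$ and a tautological functor $\Phi\colon D(M,\theta)\to D(X)$ with $\Phi(\mathcal O_m)=E_m$.*

*Proof.* The stack of simple complexes pulls back to a $\mathbb G_m$-gerbe on $M$. On it, the line bundle $\det\operatorname{RHom}(E_{m_0},-)$ has weight $27$. Its trivializations form a $\mu_{27}$-gerbe on $M$, which carries a universal complex $\mathcal U$. The gerbe and the complex are algebraic by GAGA. Let $\Phi$ be the functor with kernel $\mathcal U$.

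By construction and Serre duality, $\det\mathcal K$ is trivial on $M\times\{m_0\}$ and on $\{m_0\}\times M$. Since $H^1(\mathcal O_M)=0$, it is trivial. This is (c).

Next we prove (a). We have $\operatorname{Ext}^1(E_m,E_m)=T_mM$, and hence $\dim\operatorname{Ext}^2(E_m,E_m)=45$ for all $m$. So $\mathcal H^2$ is a vector bundle of rank $45$. It is self-dual by Serre duality. The square of the determinant of $\bigwedge^2T_M\to\mathcal H^2$ is therefore a regular function on $M$. It is non-zero at $m_0$, hence everywhere, and (a) follows.

The map (1.1) for $m=m'$ is multiplicative, and the pairing on $\operatorname{Ext}^2$ is perfect. Thus we also get that the composition
$$\textstyle\bigwedge^4T_mM\longrightarrow\operatorname{Ext}^4(E_m,E_m)\xrightarrow{\ \operatorname{tr}\ }H^4(\mathcal O_X)\tag{1.5}$$
is non-zero.

It remains to prove (b). By (1.4), the map $\operatorname{Hom}(\operatorname{Id},\Phi\Phi^R)\to HH^0(X)$ is dual to $HH^8(X)\to\operatorname{Ext}^8(\mathcal U,\mathcal U)$. So we must show that a generator $\zeta$ of $HH^8(X)=H^4(\bigwedge^4T_X)$ acts non-trivially on $\mathcal U$. It acts by contraction with the fourth power of the Atiyah class [Ca]. Up to a non-zero factor, the trace of its action is
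$$\zeta\lrcorner\operatorname{ch}_4(\mathcal U)\in H^8(\mathcal O_{M\times X}).$$
Here $\operatorname{ch}_4(\mathcal U)$ is computed on the gerbe, whose rational cohomology is that of $M\times X$.

This trace is non-zero exactly when $\operatorname{ch}_4(\mathcal U)$ has a non-zero component in $H^{0,4}(M)\otimes H^{4,0}(X)$. As $\operatorname{ch}_4(\mathcal U)$ is rational, that component is conjugate to the component in $H^0(\Omega^4_M)\otimes H^4(\mathcal O_X)$. The value of the latter at $m$ is a non-zero multiple of (1.5). ∎

Let $Z\subset\mathbb P^5$ be a smooth cubic fourfold. Its variety of lines $X=F(Z)$ is of type $K3^{[2]}$, and the Plücker class $h$ has square $6$ and divisibility $2$ [BD]. The lines in a smooth hyperplane section of $Z$ form a smooth Lagrangian surface $F\subset X$ [Vo]. By [CG], the Betti numbers of $F$ are $1,10,45,10,1$, cup product gives $\bigwedge^2H^1(F,\mathbb C)\cong H^2(F,\mathbb C)$, and $K_F=h|_F$. Our main geometric input is the following result.

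**Theorem 1.6** (Bottini [Bo2]). *Let $Z$ be general. The connected component $M$ of the moduli space of Gieseker semistable sheaves on $F(Z)$ which contains $\mathcal O_F$ consists of stable sheaves. It is a smooth projective HK manifold of type $OG10$.*

**Corollary 1.7.** *For general $Z$ there is a tautological functor $D(M,\theta)\to D(F(Z))$ such that one of the $E_m$ is $\mathcal O_F$.*

*Proof.* We check the hypotheses of Proposition 1.5. We have $\chi(\mathcal O_F,\mathcal O_F)=c_2(\Omega_F)=27$, and hypothesis (2) holds by stability.

Since $M$ is smooth, the groups $\operatorname{Ext}^i(\mathcal O_F,\mathcal O_F)$ have dimensions $1,10,45,10,1$. Hence the multiplicative spectral sequence
$$H^p(F,\Omega_F^q)\Rightarrow\operatorname{Ext}^{p+q}(\mathcal O_F,\mathcal O_F)$$
degenerates. Hypothesis (3) now follows from $\bigwedge^2H^1(F,\mathbb C)\cong H^2(F,\mathbb C)$. ∎

## 2. Simultaneous deformation

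The first two subsections prove the following result. The third one counts the moduli of the categories so obtained.

**Theorem 2.1.** *Let $\Phi_0\colon D(M,\theta)\to\mathcal C_0$ be tautological. Let $\mathcal M\to S$ be any smooth projective family with fiber $M$ over $0\in S$. After replacing $S$ by an affine étale neighborhood of $0$, the triple $(\theta,\mathcal C_0,\Phi_0)$ extends over $S$. Every $\mathcal C_s$ is then a noncommutative HK fourfold, and every $\Phi_s$ is tautological.*

By proper base change we may assume that $S$ is affine and that $\theta$ extends to $\mathcal M$. Choose a generator $G$ of $D(\mathcal M,\theta)$, and let $\mathcal B$ be a semi-free model of the $\mathcal O(S)$-algebra $\operatorname{REnd}(G)$. Let $B$ be its fiber at $0$, and put
$$C:=\operatorname{REnd}(\Phi_0(G_0)).$$
By (b), every object $E$ of $\mathcal C_0$ is a summand of $\Phi_0\Phi_0^R(E)$. Thus $\Phi_0(G_0)$ generates $\mathcal C_0$, and $\Phi_0$ is extension of scalars along the algebra map $B\to C$. The kernel $\mathcal K$ corresponds to $C$ viewed as a $B$-bimodule. The counit is the multiplication $\mu\colon C\otimes_BC\to C$. We will deform $C$ as an algebra under $\mathcal B$.

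### 2.1. The obstruction

Let $\Omega$ be the fiber of $\mu$, and put
$$\operatorname{Ob}:=\operatorname{Ext}^2_{C^e}(\Omega,C).$$
The universal derivation $C\to\Omega$, $c\mapsto c\otimes1-1\otimes c$, is a map of $B$-bimodules. By composition, a class $\omega\in\operatorname{Ob}$ gives a morphism $\omega_{\mathcal K}\colon\mathcal K\to\mathcal K[2]$. Define
$$t\colon\operatorname{Ob}\longrightarrow H^2(\mathcal O_{M\times M}),\qquad t(\omega):=\operatorname{tr}(\omega_{\mathcal K}).$$

**Claim 2.2.** *The map $t$ is injective.*

*Proof.* We have $\operatorname{Ext}^*_{C^e}(C\otimes_BC,C)=\operatorname{Ext}^*(\Phi_0,\Phi_0)$. Hence there is an exact sequence
$$HH^2(C)\longrightarrow\operatorname{Ext}^2(\Phi_0,\Phi_0)\longrightarrow\operatorname{Ob}\longrightarrow HH^3(C)=0.$$
By Proposition 1.3 we get $\dim\operatorname{Ob}=24-23=1$. So it suffices to show that $t\ne0$.

Let $\bar\sigma$ be a generator of $H^2(\mathcal O_M)$, viewed as a map of bimodules $B\to B[2]$. Its image in $\operatorname{Ext}^2(\Phi_0,\Phi_0)$ is
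$$C\otimes_BB\otimes_BC\xrightarrow{\ 1\otimes\bar\sigma\otimes1\ }C\otimes_BC[2]\xrightarrow{\ \mu\ }C[2].$$
Let $\omega$ be the resulting element of $\operatorname{Ob}$. Composing with $c\mapsto c\otimes1-1\otimes c$, we see that $\omega_{\mathcal K}$ is the difference of the right and left actions of $\bar\sigma$ on $\mathcal K$. These actions are multiplication by the two pull-backs of $\bar\sigma$ to $M\times M$. By (1.2),
$$t(\omega)=\pm27\,(p_1^*\bar\sigma-p_2^*\bar\sigma)\ne0.\qquad∎$$

**Proposition 2.3.** *Let $R'\to R$ be a small extension of quotients of $\mathcal O_{S,0}$. Let $\mathcal B_R\to C_R$ be a map of proper $R$-algebras lifting $B\to C$. Then it lifts to a map $\mathcal B_{R'}\to C_{R'}$ of proper $R'$-algebras.*

*Proof.* Choose a model $C_R=\mathcal B_R\langle x_i\rangle$ which is a semi-free extension of $\mathcal B_R$. Use its reduction $B\langle x_i\rangle$ as a model for $C$. Then $\Omega=\ker\mu$ is the semi-free bimodule on the symbols $dx_i$. Thus $\operatorname{Ob}$ is the second cohomology group of the complex of derivations of $C$ which vanish on $B$.

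Let $C'$ be the graded algebra $\mathcal B_{R'}\langle x_i\rangle$. Lift the differential of $C_R$ to a derivation $d'$ of $C'$ which extends the differential of $\mathcal B_{R'}$. Then
$$d'^2=\epsilon\,\omega,$$
where $\omega$ is a closed derivation of $C$ of degree $2$ which vanishes on $B$. We will show that its class in $\operatorname{Ob}$ is zero.

The quotient $Q_R:=C_R/\mathcal B_R$ is a semi-free $\mathcal B_R$-bimodule. It is perfect over $R$, and hence perfect as a bimodule because $\mathcal B_R$ is smooth. So it corresponds to a twisted perfect complex $\mathcal Q_R$ on $\mathcal M_R\times_R\mathcal M_R$ which lifts $\mathcal Q$.

The map $d'$ induces a lifted differential on $C'/\mathcal B_{R'}$. By (O1), the obstruction to lifting $\mathcal Q_R$ is the endomorphism $\bar\omega$ of $C/B$ induced by $\omega$. Let $\pi\colon C\to C/B$ be the projection, and write $\omega=\omega'\pi$. Then $\bar\omega=\pi\omega'$. By cyclicity of the trace and (O2),
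$$t(\omega)=\operatorname{tr}(\bar\omega)=\text{the obstruction to lifting }\det\mathcal Q_R.$$

Now $\det\mathcal Q_R$ is an untwisted line bundle on $\mathcal M_R\times_R\mathcal M_R$. Its restriction to the closed fiber is $\det\mathcal K$, which is trivial by (c). Since $H^1(\mathcal O_{M\times M})=0$, it is itself trivial, and so it lifts. Thus $t(\omega)=0$. By Claim 2.2 we have $\omega=[d,\eta]$ for a derivation $\eta$ of degree $1$ which vanishes on $B$.

It follows that $d'-\epsilon\eta$ has square zero. Put $C_{R'}:=(C',d'-\epsilon\eta)$. As a complex, this is a nilpotent perturbation of $C\otimes_{\mathbb C}R'$. By the perturbation lemma it is homotopy equivalent to a finite complex of free modules, with underlying graded module $H^*(C)\otimes R'$. Hence $C_{R'}$ is proper, and its derived reduction to $R$ is $C_R$. ∎

### 2.2. Algebraization

*Proof of Theorem 2.1.* Let $(\widehat R,\mathfrak m)$ be the completion of $\mathcal O_{S,0}$. Put $R_n:=\widehat R/\mathfrak m^{n+1}$ and $\widehat B:=\mathcal B\otimes\widehat R$. Proposition 2.3 gives compatible maps $\mathcal B_{R_n}\to C_{R_n}$. Their homotopy limit gives an algebra map $\widehat B\to\widehat C$. Since $\operatorname{Perf}(\widehat R)=\lim\operatorname{Perf}(R_n)$, the algebra $\widehat C$ is proper over $\widehat R$ and has closed fiber $C$.

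We show that $\widehat C$ is smooth. The bimodule
$$P:=\widehat C\otimes_{\widehat B}\widehat C$$
is induced from the diagonal bimodule of $\widehat B$. Therefore it is perfect over $\widehat C^e$, and hence also over $\widehat R$. In particular $P$ is the homotopy limit of the $P\otimes R_n$.

By (b) there is a section $C\to C\otimes_BC$ of $\mu$. We lift it successively to maps $\widehat C\to P\otimes R_n$. The obstructions lie in
$$\operatorname{Ext}^1_{C^e}(C,C\otimes_BC)\otimes\mathfrak m^n/\mathfrak m^{n+1},$$
which is zero by (1.4) and Proposition 1.3(1). We get a map of bimodules $\widehat C\to P$. Its composition with multiplication is an isomorphism on the closed fiber, hence an isomorphism by Nakayama's lemma. So $\widehat C$ is a summand of $P$, and it is smooth.

Smooth proper algebras, and the morphisms between them, descend along filtered colimits of base rings [To1]. Thus $\widehat B\to\widehat C$ is defined over a finitely generated $\mathcal O(S)$-subalgebra $R^\flat\subset\widehat R$. By Artin approximation [Ar], the map $\operatorname{Spec}R^\flat\to S$ has a section over an étale neighborhood of $0$ which agrees at $0$ with the given formal section. Pulling back along it, we get a family of categories and a functor extending $\Phi_0$. We conclude by Lemma 1.4. ∎

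### 2.3. Parameter counts

Let $\Phi$ be a family of tautological functors over a smooth connected affine variety $S$. Suppose that the Kodaira–Spencer map of $\mathcal M\to S$ is everywhere injective.

A vector $\tau\in T_sS$ defines a first order deformation $\mathcal C_\tau$ of $\mathcal C_s$. Its *Kodaira–Spencer class* $\kappa(\tau)\in HH^2(\mathcal C_s)$ is the obstruction to lifting the diagonal bimodule to a $\mathcal C_s$-$\mathcal C_\tau$-bimodule. The action of $\kappa(\tau)$ on an object is the obstruction to lifting that object to $\mathcal C_\tau$, see [Lo, Tod]. Define $\kappa'(\tau)\in HH^2(D(M_s,\theta))$ in the same way.

**Proposition 2.4.** *The map $\kappa\colon T_sS\to HH^2(\mathcal C_s)$ is injective for all $s$.*

*Proof.* Since $\Phi_s$ deforms along $\tau$, the classes $\kappa(\tau)$ and $\kappa'(\tau)$ have the same image in $\operatorname{Ext}^2(\Phi_s,\Phi_s)$. Suppose that $\kappa(\tau)=0$. Then $\kappa'(\tau)=0$ by Proposition 1.3(2).

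So the twisted structure sheaf of the diagonal lifts to a flat sheaf on $M_s\times M_\tau$. This sheaf is locally cyclic. Its support is therefore a flat deformation of the diagonal, that is, the graph of a trivialization of $M_\tau$. Hence $\tau=0$. ∎

**Proposition 2.5.** *Suppose that $\dim S=21$, and let $s$ be very general. Then the Euler form on $K_0(\mathcal C_s)$ has rank at most $3$. In particular, $\mathcal C_s$ is not equivalent to $D(Y,\beta)$ for any smooth projective variety $Y$ and Brauer class $\beta$.*

*Proof.* Let $k\subset\mathbb C$ be a countable algebraically closed field of definition of the family. Take $s$ lying over the generic point of $S_k$. A vector $\tau\in T_sS$ is then a $k$-derivation $k(S)\to\mathbb C$, and it extends to a derivation $\partial$ of $\mathbb C$. Base change along $z\mapsto z+\epsilon\,\partial z$ takes $\mathcal C_s$ to $\mathcal C_\tau$, so it lifts every object. Therefore the $21$-dimensional space
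$$W:=\kappa(T_sS)\subset HH^2(\mathcal C_s)$$
acts as zero on every object $E$.

The Serre functor is $[4]$, so $HH_0(\mathcal C_s)=HH^4(\mathcal C_s)^\vee$. Under this identification the Chern character of $E$ is the composition
$$HH^4(\mathcal C_s)\longrightarrow\operatorname{Ext}^4(E,E)\longrightarrow\mathbb C,$$
where the second map is the Serre trace. Since the action of $HH^*$ on $E$ is multiplicative, this functional vanishes on $W\cdot HH^2$. But
$$HH^4/(W\cdot HH^2)=\operatorname{Sym}^2(HH^2/W)$$
has dimension $3$. The Euler form factors through the Chern character [Sh], and hence it has rank at most $3$.

Suppose that $\mathcal C_s\simeq D(Y,\beta)$. Comparing Serre functors gives $\dim Y=4$. Let $U$ be a non-zero twisted vector bundle on $Y$, and let $\mathcal O_Y(1)$ be ample. Then $\chi(U(i),U(j))=p(j-i)$ for a polynomial $p$ of degree $4$. Taking finite differences shows that the matrix $(p(j-i))_{0\le i,j\le4}$ has rank $5$. This is a contradiction. ∎

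## 3. Tenfolds attached to double EPW-sextics

The sheaves of Theorem 1.6 do not survive on deformations of $F(Z)$ which lose the class $h$. In Subsection 3.1 we replace them by complexes of non-zero rank. In Subsection 3.2 we show that these complexes follow every projective deformation of the fourfold.

Say that a projective fourfold $X$ of type $K3^{[2]}$ *has Property* $(*)$ if there is a tautological functor with target $D(X)$ such that $\operatorname{rk}E_m\ne0$ and $c_1(E_m)=0$.

### 3.1. Changing the rank

We recall some facts from [Ta]. Let
$$\widetilde H:=\mathbb Q\alpha\oplus H^2(X,\mathbb Q)\oplus\mathbb Q\beta.$$
We extend the Beauville–Bogomolov form by declaring $\alpha,\beta$ isotropic and orthogonal to $H^2$, with $(\alpha,\beta)=-1$.

The Looijenga–Lunts–Verbitsky algebra $\mathfrak{so}(\widetilde H)$ acts on $H^*(X,\mathbb Q)$. Cup product with $\gamma\in H^2$ corresponds to the element $e_\gamma$ given by
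$$\alpha\mapsto\gamma,\qquad\gamma'\mapsto(\gamma,\gamma')\beta,\qquad\beta\mapsto0.$$
For non-isotropic $\gamma$, let $f_\gamma$ be the dual Lefschetz operator.

An autoequivalence of $D(X)$ acts on $\mathfrak{so}(\widetilde H)$ by conjugation, through an isometry of $\widetilde H$ that we need only up to sign. For tensor product with a line bundle $\lambda$, this isometry is $\exp e_\lambda$.

Now let $X=\Sigma^{[2]}$ with $\Sigma$ a $K3$ surface, and let $2\xi$ be the class of the divisor of non-reduced subschemes, so that $(\xi,\xi)=-2$. The spherical twist along $\mathcal O_\Sigma$ induces an autoequivalence $T$ of $D(X)$. By [Ta, §9] its isometry is the reflection in
$$u:=\exp(e_{-\xi/2})(\alpha+\beta)=\alpha-\tfrac12\xi+\tfrac34\beta,\qquad(u,u)=-2.$$

We say that an object has *type* $w\in\widetilde H$ if its Mukai vector is killed by the annihilator of $w$ in $\mathfrak{so}(\widetilde H)$; compare [Be, Ma2]. Autoequivalences transform types by the corresponding isometries.

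**Proposition 3.1.** *There exists a fourfold with Property $(*)$.*

*Proof.* Let $d=2(n^2+n+1)$ with $n\ge2$. If $Z$ is a general special cubic fourfold of discriminant $d$, then $F(Z)$ is the Hilbert square of a $K3$ surface of degree $d$ [Ha, §6.1]. Take $n$ large and divisible by $3$, and take $Z$ very general of discriminant $d$. Corollary 1.7 applies to $Z$, because a proper closed subset of the moduli space of cubics contains only finitely many divisors.

Put $X=F(Z)=\Sigma^{[2]}$. Then $\operatorname{Pic}X=\mathbb ZH\oplus\mathbb Z\xi$ with $(H,H)=d$. Since $h$ is primitive of divisibility $2$, we have $h=aH+j\xi$ with $a$ even and $j$ odd. The ideal $(h,\operatorname{Pic}X)$ is either $2\mathbb Z$ or $6\mathbb Z$. In the second case $h$ would split off orthogonally, and $3$ would divide $2d$. Hence
$$(h,\operatorname{Pic}X)=2\mathbb Z.\tag{3.1}$$

We compute the type of $\mathcal O_F$. Every $\gamma\in h^\perp$ restricts to zero on $F$. Indeed $F$ is Lagrangian, and $h^\perp$ is a simple Hodge structure for a very general cubic. Thus the middle-degree class $[F]$ is killed by $e_\gamma$, and therefore by $f_\gamma$, for all non-isotropic $\gamma\in h^\perp$. These operators generate the annihilator of $h$. By Grothendieck–Riemann–Roch and $K_F=h|_F$, the Mukai vector of $\mathcal O_F$ is $\exp(-h/2)\,[F]$. So $\mathcal O_F$ has type $h-3\beta$.

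By (3.1), tensoring with a line bundle changes the type to $w:=h+(j-2)\beta$. We have $(w,u)=2$. Applying $T$, we get the type
$$w+2u=2\alpha+(h-\xi)+(j-\tfrac12)\beta.$$
The class $h-\xi$ is divisible by $2$ in $\operatorname{Pic}X$. Tensor with $(\xi-h)/2$. Since the square of the type is still $6$, we get an object $E$ of type $2\alpha-\tfrac32\beta$.

The Mukai vector $v$ of $E$ is non-zero. It is killed by $\mathfrak{so}(H^2)$, and hence $c_1(E)=0$. For each non-isotropic $\gamma$ it is also killed by an operator $e_\gamma+c_\gamma f_\gamma$ with $c_\gamma\ne0$.

Suppose that $\operatorname{rk}E=0$. The lowest non-zero component $v_k$ of $v$ then has degree $k\ge4$, and it is killed by every $f_\gamma$. This is impossible if $k>4$. If $k=4$, then $v_4$ is killed by every $e_\gamma$ as well. So it is orthogonal to $\operatorname{Sym}^2H^2=H^4$, which is again impossible. Hence $\operatorname{rk}E\ne0$.

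Composing the functor of Corollary 1.7 with the three autoequivalences above proves the proposition. ∎

### 3.2. Deforming the fourfold

**Proposition 3.2.** *Suppose that $X$ has Property $(*)$. Let $\mathcal X\to S$ be a smooth projective family over a smooth connected variety, with fiber $X$ over $0$. Then $X_s$ has Property $(*)$ for general $s$.*

*Proof.* Let $\mathcal N\to S$ be the relative moduli space of simple complexes. By Claim 1.2, the tenfold $M$ is open in $\mathcal N_0$. We first show that $\mathcal N\to S$ is smooth along $M$.

Let $R'\to R$ be a small extension of quotients of $\mathcal O_{S,0}$. Suppose inductively that $\mathcal N_R$ is smooth over $R$ along $M$. Take an affine étale chart $U_R$ over $M$ which carries a universal complex, and lift it to a smooth $R'$-scheme $U_{R'}$. The obstruction to lifting the universal complex is a section of $\mathcal H^2$ over the closed fiber of $U_R$.

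Let $m$ be a point of that fiber. Every $R$-point of $U_R$ through $m$ extends to $U_{R'}$. So, by (O1), the value of the obstruction at $m$ is the obstruction to lifting the deformation $E_{m,R}$ given by any such $R$-point. In particular it does not depend on the chart. The local obstructions therefore glue to a section
$$o\in H^0(M,\mathcal H^2).$$

By (1.3) this space is a line. If $\bar\sigma_X$ generates $H^2(\mathcal O_X)$, the line contains the section $m\mapsto\bar\sigma_X\cdot\operatorname{id}_{E_m}$, whose trace is $\operatorname{rk}(E_m)\,\bar\sigma_X\ne0$. Hence $o$ is determined by the trace of $o(m)$. By (O2), this trace is the obstruction to lifting $\det E_{m,R}$. That line bundle is trivial, because $c_1(E_m)=0$ and $H^1(\mathcal O_X)=0$. So $o=0$.

We get a map $U_{R'}\to\mathcal N_{R'}$, which is étale by the fiberwise criterion for flatness. This completes the induction.

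Choose local holomorphic trivializations of $\mathcal N\to S$ along $M$. The germs of their transition functions satisfy the cocycle condition. Since $M$ is compact, they define a proper holomorphic submersion $\{M_s\}$ over a classical neighborhood of $0$, together with an étale map to $\mathcal N$.

For $s$ near $0$, the manifold $M_s$ is Kähler of type $OG10$. It is Moishezon, because it is étale over the algebraic space $\mathcal N_s$. Hence it is projective. The hypotheses of Proposition 1.5 hold near $0$ by semicontinuity, as in the proof of Lemma 1.4. The rank and $c_1$ of the complexes do not change. So $X_s$ has Property $(*)$ for all $s$ in a classical neighborhood of $0$.

Such a neighborhood contains a point $s$ which is generic over a countable algebraically closed field of definition of $\mathcal X\to S$. Spread out $M_s$, its gerbe and its universal complex over an irreducible variety dominating $S$. Lemma 1.4 then gives Property $(*)$ on a dense Zariski open subset of $S$. ∎

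**Corollary 3.3.** *The general member of every component of the moduli space of polarized fourfolds of type $K3^{[2]}$ has Property $(*)$. In particular the general double EPW-sextic has it.*

*Proof.* The first statement follows from Propositions 3.1, 3.2 and 4.1. The second follows because smooth double EPW-sextics form a locally complete family [OG2, OG3]. ∎

### 3.3. Proof of the Main Theorem

Say that a projective manifold $M$ of type $OG10$ *has Property* $(**)$ if, for some $\theta$, there is a tautological functor from $D(M,\theta)$ to a noncommutative HK fourfold of type $K3^{[2]}$.

By Corollary 1.7, some $M$ has this property. By Theorem 2.1, it passes from $M$ to the general polarized deformation of $(M,L)$, for every ample $L$. By Proposition 4.1, it holds for the general member $(M,L)$ of every component $\mathcal P$.

Apply Theorem 2.1 to an algebraization of the universal deformation of $(M,L)$. After shrinking, the base is smooth and connected of dimension $21$, and the family is locally universal at every point. This gives Item (1). Item (2) is Claim 1.2. Item (3) follows from Propositions 2.4 and 2.5.

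For Item (4), Corollary 3.3 gives a tautological functor $D(M,\theta)\to D(X)$. Choose a polarization of $M$ and apply the previous paragraph to this functor. ∎

## 4. Appendix: Change of polarization

Fix one of the deformation types $K3^{[2]}$ and $OG10$, and let $\Lambda$ be its Beauville–Bogomolov lattice. Fix a connected component $\mathfrak M$ of the moduli space of marked manifolds. Its stabilizer $\Gamma\subset O(\Lambda)$ has finite index. We use the following consequences of the Torelli theorem, see [Ma1] and [AV1, AV2].

- For a primitive $\ell\in\Lambda$ of positive square, the points of $\mathfrak M$ at which $\ell$ is ample form a connected set. It maps onto a component $\mathcal P_\ell$ of the moduli space of polarized manifolds. This component depends only on the orbit $\Gamma\ell$, and every component arises in this way.
- The positive cone is divided into chambers by the hyperplanes orthogonal to certain integral $(1,1)$-classes $w$. These classes satisfy $-K\le w^2<0$, where $K$ depends only on the deformation type. The chambers are the Kähler cones of the points of $\mathfrak M$ with the given period.

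**Proposition 4.1.** *Consider a property of projective manifolds of the given type, which holds for at least one of them. Suppose that, whenever it holds for $Y$ and $L$ is a primitive ample class on $Y$, it holds for the general member of the component containing $(Y,L)$. Then it holds for the general member of every component.*

*Proof.* The property holds on a dense open subset of some $\mathcal P_{\ell_1}$. Let $\mathcal P_{\ell_2}$ be another component. Moving $\ell_2$ by $\Gamma$, we may assume that it is not proportional to $\ell_1$.

Rational isotropic vectors are Zariski dense in the isotropic cone of $\ell_2^\perp$. Choose an isotropic $e\in\Lambda\cap\ell_2^\perp$ which is neither orthogonal to $\ell_1$ nor in the span of $\ell_1,\ell_2$. The Eichler transvection
$$x\mapsto x+(x,\ell_2)e-(x,e)\ell_2-\tfrac12\ell_2^2\,(x,e)\,e$$
has a power in $\Gamma$. Hence $\Gamma\ell_2$ contains vectors $\ell=\ell_2+ce$ with $k:=(\ell_1,\ell)$ arbitrarily large. Put
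$$d_1:=\ell_1^2,\qquad d_2:=\ell^2=\ell_2^2,\qquad D:=k^2-d_1d_2.$$
Let $N$ be the saturation of $\langle\ell_1,\ell\rangle$, and let $\nu$ be the index of $\langle\ell_1,\ell_2,e\rangle$ in its saturation. Every $w\in N$ can be written as $a\ell_1+b\ell$ with $a,b\in\frac1\nu\mathbb Z$.

We claim that, for large $k$, no $w\in N$ satisfies both $-K\le w^2<0$ and $(w,\ell_1)(w,\ell)\le0$. Suppose that $w$ does, and put $x=(w,\ell_1)$, $y=(w,\ell)$. Then
$$a=\frac{ky-d_2x}{D},\qquad b=\frac{kx-d_1y}{D},\qquad w^2=\frac{2kxy-d_2x^2-d_1y^2}{D}.$$
Since $xy\le0$, we get $|x|,|y|\le k\sqrt K$. So $(a,b)$ belongs to a finite set which is independent of $k$. On the other hand
$$w^2=a^2d_1+b^2d_2+2abk.$$
This is negative only if $ab<0$, and then it is less than $-K$ for large $k$. The claim follows.

By the claim, if a marked manifold has Picard lattice $N$, then $\ell_1$ and $\ell$ lie in the same chamber. Thus $N$ defines a divisor in $\mathcal P_{\ell_1}$, at whose very general point $\ell$ is ample as well. Since $|\operatorname{disc}N|\ge D/\nu^2$ tends to infinity, we get infinitely many such divisors. One of them meets the open set where the property holds.

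Hence the property holds for a member of $\mathcal P_\ell=\mathcal P_{\ell_2}$. By hypothesis it then holds for the general member. ∎

## References

[Ad] N. Addington, *New derived symmetries of some hyperkähler varieties*, Algebr. Geom. 3 (2016).

[AV1] E. Amerik, M. Verbitsky, *Rational curves on hyperkähler manifolds*, IMRN (2015).

[AV2] E. Amerik, M. Verbitsky, *Morrison–Kawamata cone conjecture for hyperkähler manifolds*, Ann. Sci. ÉNS 50 (2017).

[Ar] M. Artin, *Algebraic approximation of structures over complete local rings*, Publ. Math. IHÉS 36 (1969).

[BLMNPS] A. Bayer, M. Lahoz, E. Macrì, H. Nuer, A. Perry, P. Stellari, *Stability conditions in families*, Publ. Math. IHÉS 133 (2021).

[BD] A. Beauville, R. Donagi, *La variété des droites d'une hypersurface cubique de dimension 4*, C. R. Acad. Sci. Paris 301 (1985).

[Be] T. Beckmann, *Atomic objects on hyper-Kähler manifolds*, J. Algebraic Geom. 34 (2025).

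[Bo1] A. Bottini, *Towards a modular construction of OG10*, Compos. Math. 160 (2024).

[Bo2] A. Bottini, *O'Grady's tenfolds from stable bundles on hyper-Kähler fourfolds*, arXiv:2411.18528.

[BMS] A. Bottini, E. Macrì, P. Stellari, *Hyper-Kähler varieties: Lagrangian fibrations, atomic sheaves, and categories*, arXiv:2603.23033.

[CV] D. Calaque, M. Van den Bergh, *Hochschild cohomology and Atiyah classes*, Adv. Math. 224 (2010).

[Ca] A. Căldăraru, *The Mukai pairing, II: the Hochschild–Kostant–Rosenberg isomorphism*, Adv. Math. 194 (2005).

[dCRS] M. A. de Cataldo, A. Rapagnetta, G. Saccà, *The Hodge numbers of O'Grady 10 via Ngô strings*, J. Math. Pures Appl. 156 (2021).

[CG] C. H. Clemens, P. Griffiths, *The intermediate Jacobian of the cubic threefold*, Ann. of Math. 95 (1972).

[Ha] B. Hassett, *Special cubic fourfolds*, Compos. Math. 120 (2000).

[KP] A. Kuznetsov, A. Perry, *Derived categories of Gushel–Mukai varieties*, Compos. Math. 154 (2018).

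[LSV] R. Laza, G. Saccà, C. Voisin, *A hyper-Kähler compactification of the intermediate Jacobian fibration associated with a cubic 4-fold*, Acta Math. 218 (2017).

[LPZ] C. Li, L. Pertusi, X. Zhao, *Elliptic quintics on cubic fourfolds, O'Grady 10, and Lagrangian fibrations*, Adv. Math. 408 (2022).

[Li] M. Lieblich, *Moduli of complexes on a proper morphism*, J. Algebraic Geom. 15 (2006).

[Lo] W. Lowen, *Hochschild cohomology, the characteristic morphism and derived deformations*, Compos. Math. 144 (2008).

[Ma1] E. Markman, *A survey of Torelli and monodromy results for holomorphic-symplectic varieties*, in Complex and Differential Geometry, Springer (2011).

[Ma2] E. Markman, *Stable vector bundles on a hyper-Kähler manifold with a rank 1 obstruction map are modular*, Kyoto J. Math. 64 (2024).

[MM] E. Markman, S. Mehrotra, *Integral transforms and deformations of K3 surfaces*, arXiv:1507.03108.

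[OG1] K. G. O'Grady, *Desingularized moduli spaces of sheaves on a K3*, J. reine angew. Math. 512 (1999).

[OG2] K. G. O'Grady, *Irreducible symplectic 4-folds and Eisenbud–Popescu–Walter sextics*, Duke Math. J. 134 (2006).

[OG3] K. G. O'Grady, *Double covers of EPW-sextics*, Michigan Math. J. 62 (2013).

[PPZ] A. Perry, L. Pertusi, X. Zhao, *Stability conditions and moduli spaces for Kuznetsov components of Gushel–Mukai varieties*, Geom. Topol. 26 (2022).

[STV] T. Schürg, B. Toën, G. Vezzosi, *Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes*, J. reine angew. Math. 702 (2015).

[Sh] D. Shklyarov, *Hirzebruch–Riemann–Roch-type formula for DG algebras*, Proc. London Math. Soc. 106 (2013).

[Ta] L. Taelman, *Derived equivalences of hyperkähler varieties*, Geom. Topol. 27 (2023).

[Tod] Y. Toda, *Deformations and Fourier–Mukai transforms*, J. Differential Geom. 81 (2009).

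[To1] B. Toën, *Anneaux de définition des dg-algèbres propres et lisses*, Bull. London Math. Soc. 40 (2008).

[To2] B. Toën, *Derived Azumaya algebras and generators for twisted derived categories*, Invent. Math. 189 (2012).

[TV] B. Toën, M. Vaquié, *Moduli of objects in dg-categories*, Ann. Sci. ÉNS 40 (2007).

[Vo] C. Voisin, *Sur la stabilité des sous-variétés lagrangiennes des variétés symplectiques holomorphes*, in Complex Projective Geometry, Cambridge Univ. Press (1992).
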